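# Fast scrambling of mean-field bosons in a weak noisy potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $N$ mean-field bosons on finitely many sites in an external potential that fluctuates randomly in time. The noise may be arbitrarily weak and may act on a single site. We prove that the Hartree flow has a positive Lyapunov exponent $\lambda$ and that out-of-time-ordered correlators (OTOCs) grow exponentially until they saturate, abruptly, at time $\lambda^{-1}\log N$. Every condensate survives until time $(2\lambda)^{-1}\log N$ and then fragments completely. From a time of order $\log N$ onwards, correlators of every fixed order take their random-matrix values in every initial state. The proofs rest on a spectral gap, uniform in $N$, for each moment of the many-body evolution.

## 1 Introduction

A chaotic quantum system of $N$ particles is expected to hide local information quickly. The usual diagnostic is the OTOC, the mean square of a commutator $[A(t),B]$. The predicted picture has three stages: exponential growth governed by a classical Lyapunov exponent, saturation at a time of order $\log N$, and random-matrix behavior afterwards [2, 3].

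For mean-field bosons, Lemm and Rademacher [1] expressed the large-$N$ limit of the OTOC at fixed time through the linearized Hartree dynamics. They asked for a proof of exponential growth and for its relation to the Lyapunov exponent. A complete answer faces two obstacles. One must show that typical Hartree trajectories are unstable. One must also control the many-body dynamics after time $\log N$, where Bogoliubov theory and Egorov's theorem [4] cease to apply.

We overcome both obstacles on a finite lattice with weak noise, and prove all three stages.

### 1.1 Hamiltonian

Fix $d\ge2$. The Hilbert space is $\mathcal H_N=\mathrm{Sym}^N\mathbb C^d$, of dimension $D_N=\binom{N+d-1}{d-1}$. Let $h$ be Hermitian on $\mathbb C^d$, let $v$ be Hermitian and exchange-symmetric on $\mathbb C^d\otimes\mathbb C^d$, and set
$$H_N=\sum_{j=1}^N h^{(j)}+\frac1N\sum_{i<j}v^{(ij)}.$$
Given finitely many Hermitian matrices $V_r$ and independent Brownian motions $W_r$, the unitary evolution solves the Stratonovich equation
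$$i\,dU_t=H_NU_t\,dt+\sum_r\sum_{j=1}^N V_r^{(j)}U_t\circ dW_r,\qquad U_0=1. \tag{1.1}$$

The main example is the Bose–Hubbard model, where $v=g\sum_p|pp\rangle\langle pp|$ with $g\neq0$. Our results cover two settings, for every $\kappa\ne0$:

- $h$ is a hopping matrix on any connected graph, and $V_p=\kappa|p\rangle\langle p|$ for every site $p$.
- $h$ is a hopping matrix on a chain, and the only noise is $V_1=\kappa|1\rangle\langle1|$ at one end.

All particles feel the same classical noise. If $v=0$, product states stay product states and nothing is scrambled, so the effects below are caused by the interaction.

### 1.2 Initial state and the nonlinear Hartree equation

A condensate is a state $\varphi^{\otimes N}$ with $\|\varphi\|=1$. At fixed time and large $N$, it follows the Hartree equation
$$i\,d\varphi_t=\big(h+\mathrm{tr}_2[v(1\otimes|\varphi_t\rangle\langle\varphi_t|)]\big)\varphi_t\,dt+\sum_rV_r\varphi_t\circ dW_r. \tag{1.2}$$
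Let $\Phi_t$ be the induced flow on the manifold $M$ of rank-one projections. It preserves the unitarily invariant probability measure $dx$. Its top Lyapunov exponent is
$$\lambda=\lim_{t\to\infty}\frac1t\,\mathbb E\int_M\log\|d\Phi_t(x)\|\,dx\ \ge0,$$
where the limit exists by subadditivity.

### 1.3 Observables and summary of main results

For nonzero traceless Hermitian matrices $A,B$, put $\mathcal A=\sum_jA^{(j)}$, $\mathcal B=\sum_jB^{(j)}$ and $\mathcal A(t)=U_t^*\mathcal AU_t$. We average the OTOC over the initial condensate:
$$C_N^{A,B}(t)=\frac1{N^2}\int\big\|[\mathcal A(t),\mathcal B]\varphi^{\otimes N}\big\|^2d\varphi=\frac{\mathrm{tr}\,|[\mathcal A(t),\mathcal B]|^2}{N^2D_N}.$$
It is of order one initially and is at most of order $N^2$. Write $\sigma_A=\mathrm{tr}A^2/(d(d+1))$.

**Theorem 2.1** shows that $\lambda>0$, that the OTOC grows exponentially until it is of order $N^2$, and that
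$$\boxed{\lim_{N\to\infty}\frac{\mathbb E\,C_N^{A,B}(\theta\log N)}{N^2}=\begin{cases}0,&\theta<1/\lambda,\\ 2\sigma_A\sigma_B,&\theta>1/\lambda.\end{cases}}$$
The second value is that of a Haar-random unitary on $\mathcal H_N$. **Theorem 2.2** gives the sharp lifetime of every condensate. **Theorem 2.3** shows that each moment of $U_t$ converges to the Haar moment at a rate independent of $N$. Thus $U_t$ becomes an approximate unitary $k$-design in time $O_k(\log N)$.

Lieb–Robinson bounds for mean-field systems [5] show that scrambling takes at least a time $c\log N$. Growth and saturation in Bose–Hubbard systems were derived by nonrigorous semiclassics in [3], and logarithmic condensate lifetimes were predicted in [6]. Scrambling and design properties are known for circuits and Brownian models with random *interactions* [7]. For (1.1) at fixed $N$, convergence to Haar moments follows from controllability [8], but that argument gives no rate uniform in $N$. Rapid convergence for bosonic circuits with one fixed nonlinear gate was observed numerically in [9]. To our knowledge, neither the uniform gap nor the sharp times have been proved before.

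The noise and the finiteness of $d$ are essential to our proofs. We do not treat the autonomous Hamiltonian on $\mathbb R^3$ considered in [1].

## 2 Setup and main results

### The nondegeneracy condition

Let $\tau_1,\dots,\tau_m$, with $m=d^2-1$, be an orthonormal basis of the traceless Hermitian matrices. We write $x_A=\mathrm{tr}(Ax)$ and use $x_a=x_{\tau_a}$ as coordinates, so that $M\subset\mathbb R^m$. Define
$$\{x_A,x_B\}=x_{i[A,B]},\qquad \delta_f=\{f,\cdot\},\qquad \mathcal E(x)=\mathrm{tr}(hx)+\tfrac12\mathrm{tr}\big(v(x\otimes x)\big),$$
and abbreviate $\delta_r=\delta_{x_{V_r}}$. The generator of (1.2) is $\mathcal G=\delta_{\mathcal E}+\frac12\sum_r\delta_r^2$.

Let $\mathcal P$ be the Poisson algebra of complex polynomials on $M$. Let $\mathfrak g$ be its smallest Lie subalgebra that contains $1$ and all $x_{V_r}$ and is stable under $\delta_{\mathcal E}$. We assume throughout that
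$$\mathfrak g=\mathcal P. \tag{H}$$
Lemma 3.1 verifies (H) for both Bose–Hubbard examples. Constants may depend on $d,h,v,V_r$ and on fixed observables, but never on $N$ or $t$.

### Operator size

Let $\mathfrak O$ be the space of operators on $\mathcal H_N$, with the Hilbert–Schmidt product. We use the standard decompositions under $SU(d)$,
$$\mathcal P=\bigoplus_{\ell\ge0}\mathcal P_\ell,\qquad \mathfrak O=\bigoplus_{\ell=0}^N\mathfrak O_\ell,\qquad \mathfrak O_\ell\cong\mathcal P_\ell .$$
The summands are irreducible and pairwise inequivalent. Those with $\ell\le L$ span the polynomials of degree at most $L$, respectively the $L$-body operators. For $L\le N$, both spaces have dimension $D_L^2$. We call $\ell$ the *size*, as in [10], and let $P_\ell$ project onto $\mathfrak O_\ell$.

Set $J_a=\sum_j\tau_a^{(j)}$ and $X_a=[J_a,\cdot\,]$. The Casimir operator $\mathcal C=\sum_aX_a^2$ equals $2\ell(\ell+d-1)$ on $\mathfrak O_\ell$. We put $\Lambda=(1+\mathcal C)^{1/2}$, which is comparable to $1+\ell$.

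For a unit vector $Z\in\mathfrak O$ and an operator $F$ on $\mathfrak O$, define
$$Z_t=U_tZU_t^*,\qquad \langle F\rangle_t=\mathbb E\langle Z_t,FZ_t\rangle .$$
The size $\ell_t$ of $Z_t$ is the random variable with $\mathbb P(\ell_t=\ell)=\langle P_\ell\rangle_t$. For $Z=\mathcal B/\|\mathcal B\|_{\rm HS}$ we have
$$\mathbb E\,C_N^{A,B}(t)=\beta_N\big\langle[\mathcal A,\cdot\,]^2\big\rangle_t,\qquad \beta_N=\frac{\mathrm{tr}\,\mathcal B^2}{N^2D_N}\to\sigma_B. \tag{2.1}$$

### First main result: growth and saturation of the OTOC

**Theorem 2.1 (Sharp scrambling time).** *We have $\lambda>0$. For every $x\in M$ and $0\ne y\in T_xM$, almost surely $t^{-1}\log|d\Phi_t(x)y|\to\lambda$. Moreover, the following hold for $Z=\mathcal B/\|\mathcal B\|_{\rm HS}$.*

*(i) **Exponential growth.** For every $\eta>0$ there are $s,c,C>0$ such that, for all large $N$, all $t\ge0$ and all $R\ge1$,*
$$\mathbb P\Big(R^{-1}\min\{e^{(\lambda-\eta)t},N\}\le\ell_t\le Re^{(\lambda+\eta)t}\Big)\ge1-CR^{-s},$$
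$$\sum_a\mathbb E\,C_N^{\tau_a,B}(t)\ge c\min\{e^{2(\lambda-\eta)t},N^2\}.$$

*(ii) **Saturation.** Let $t_*=\lambda^{-1}\log N$. For every $\epsilon>0$, as $N\to\infty$,*
$$\sup_{t\le(1-\epsilon)t_*}\frac{\mathbb E\,C_N^{A,B}(t)}{N^2}\to0,\qquad \sup_{t\ge(1+\epsilon)t_*}\Big|\frac{\mathbb E\,C_N^{A,B}(t)}{N^2}-2\sigma_A\sigma_B\Big|\to0.$$

Rare trajectories can make a mean OTOC grow faster than $e^{2\lambda t}$ [11]. The theorem shows that $\lambda$ nevertheless determines the typical size and the scrambling time.

### Additional main results: condensates and higher-order OTOCs

**Theorem 2.2 (Lifetime of a condensate).** *Let $\gamma_t$ be the one-particle density matrix of $U_t\varphi^{\otimes N}$. For every $\epsilon>0$, uniformly in $\varphi$,*
$$\sup_{t\le(1-\epsilon)t_*/2}\mathbb E\big(1-\mathrm{tr}\gamma_t^2\big)\to0,\qquad \sup_{t\ge(1+\epsilon)t_*/2}\mathbb E\big\|\gamma_t-\tfrac1d\big\|_{\rm HS}^2\to0.$$

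Let $\pi_k(U)=U^{\otimes k}\otimes\overline U^{\otimes k}$, acting on $\mathfrak O^{\otimes k}$. Let $\Pi_k$ be its average over Haar measure on $U(D_N)$.

**Theorem 2.3 (Uniform spectral gap).** *For every $k\ge1$ there are $c_k,C_k,N_k>0$ such that*
$$\|\mathbb E\,\pi_k(U_t)-\Pi_k\|\le C_ke^{-c_kt}\qquad\text{for all } N\ge N_k,\ t\ge0.$$

**Corollary 2.4.** *For all $k,p\ge1$ there is $C$ such that the following hold for large $N$ and all $t\ge C\log N$.*

*(i) For every density matrix $\rho$ and all contractions $F_i,G_i$ on $\mathcal H_N$, the correlator $\mathbb E\,\mathrm{tr}[\rho F_1(t)G_1\cdots F_k(t)G_k]$ is within $N^{-p}$ of its Haar value.*

*(ii) For every pure initial state, the $n$-particle density matrix satisfies*
$$\Big|\mathbb E\,\mathrm{tr}(\gamma_t^{(n)})^2-\frac{D_N}{D_N+1}\Big(\frac1{D_n}+\frac1{D_{N-n}}\Big)\Big|\le N^{-p}.$$

By (ii), the mean entanglement entropy between any two complementary groups of particles is within $O(1)$ of the maximum allowed by Bose symmetry.

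### Structure of the paper

Section 3 treats the Hartree flow, and Section 4 develops a calculus for operators of all sizes. We prove Theorem 2.3 in Section 5, control the growth of the size in Section 6, and deduce the other results in Section 7.

Several ideas have classical sources. The contradiction argument follows the use of defect measures for damped waves, with a second microlocalization [12]. The obstruction at intermediate sizes is Furstenberg's [13]. The Lyapunov functions of Section 6 are operator versions of those used for stochastic flows [14]. The description of an OTOC by two separating trajectories appears in [15].

## 3 Properties of the Hartree flow

The function $z^\ell$, where $z=x_{|1\rangle\langle d|}$, is a highest-weight vector of $\mathcal P_\ell$. With $n=x_{|1\rangle\langle1|}$, we have
$$\{z^2,nz^{\ell-1}\}=-2iz^{\ell+1},\qquad \ell\ge1. \tag{3.1}$$

**Lemma 3.1.** *(a) Condition (H) holds if $\mathcal P_1\subset\mathfrak g$ and $\mathcal E$ is not affine on $M$. In particular, it holds in both examples of Section 1.1.*

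*(b) Let $f\mapsto\delta_f$ be a Lie algebra representation of $\mathcal P$ with $\delta_1=0$. Suppose that linear functionals $\omega^t$ on the representation space satisfy $\partial_t\omega^t=\pm\omega^t\delta_{\mathcal E}$ and $\omega^t\delta_r=0$ on an interval. Then $\omega^t\delta_f=0$ for all $f\in\mathcal P$.*

*Proof.* (a) The space $\mathfrak g$ is $SU(d)$-invariant, so it is a sum of spaces $\mathcal P_\ell$. Some element of $\{\mathcal E,\mathcal P_1\}$ has a nonzero component in $\mathcal P_2$. Hence $\mathcal P_2\subset\mathfrak g$, and (3.1) gives all $\mathcal P_\ell$ by induction.

In the examples, $\sum_p|\varphi_p|^4$ is not affine and Poisson-commutes with every $|\varphi_p|^2$. Identify affine functions with matrices. Whenever $\mathfrak g$ contains $|p\rangle\langle p|$, it then contains $[h,|p\rangle\langle p|]$. With noise on all sites, further commutators give $|p\rangle\langle q|$ and $|q\rangle\langle p|$ for every edge, and these generate $\mathcal P_1$. On the chain we obtain successively $|1\rangle\langle2|$, $|2\rangle\langle1|$, $|2\rangle\langle2|$, $|2\rangle\langle3|$, and so on.

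(b) The functions $f$ with $\omega^t\delta_f=0$ for all $t$ form a Lie subalgebra. Differentiating this identity gives $\omega^t\delta_{\mathcal E}\delta_f=0$, and we also have $\omega^t\delta_f\delta_{\mathcal E}=0$. The subalgebra is therefore stable under $\delta_{\mathcal E}$, and (H) applies. ∎

We let $\delta_f$ act diagonally on powers of $M$. It also acts on the unit tangent bundle
$$\Sigma=\{(x,y):x\in M,\ xy+yx=y,\ |y|=1\},\qquad y=\sum_ay_a\tau_a .$$
Writing $b_a=\{f,x_a\}$, the lifted field is
$$\dot x=b(x),\qquad \dot y=b'(x)y-q_f\,y,\qquad q_f(x,y)=y\cdot b'(x)y. \tag{3.2}$$
The group $SU(d)$ acts transitively on $\Sigma$. Put $q=q_{\mathcal E}$. The noise fields are isometric, so
$$\log|d\Phi_t(x)y|=\int_0^tq(x_u,y_u)\,du, \tag{3.3}$$
where $(x_u,y_u)$ is the lifted diffusion.

We use Hörmander's theorem [16]: a sum of squares of real vector fields plus a drift is hypoelliptic wherever these fields and their brackets span the tangent space. By the closed graph theorem, locally bounded families of solutions are then precompact in $C^\infty_{\rm loc}$.

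**Lemma 3.2.** *For every $\eta>0$ there is a real polynomial $\psi$ such that $|q+\mathcal G\psi-\lambda|\le\eta$ on $\Sigma$.*

*Proof.* By (H) and transitivity, every stationary probability measure $\nu$ on $\Sigma$ has a smooth density. Let $\rho$ be the density of its marginal on $M$. Multiplying $\mathcal G^*\rho=0$ by $\rho$ and integrating gives $\delta_r\rho=0$. Then $\delta_{\mathcal E}\rho=0$, so $\rho=1$ by (H).

If $e$ is a top singular direction of $d\Phi_t(x)$, then
$$0\le\log\|d\Phi_t(x)\|-\log|d\Phi_t(x)y|\le-\log|y\cdot e|.$$
The $\nu$-integral of the right side is bounded uniformly in $t$. Together with (3.3), this gives $\int q\,d\nu=\lambda$.

Every long-time limit of mean occupation measures is stationary. Hence $T^{-1}\int_0^Te^{t\mathcal G}q\,dt\to\lambda$ uniformly on $\Sigma$. This average equals $q+\mathcal G\psi_T$, where $\psi_T=\int_0^T(1-t/T)e^{t\mathcal G}q\,dt$. Take $T$ large and approximate $\psi_T$ by a polynomial in $C^2$. ∎

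**Lemma 3.3.** *For smooth real $p$ on $M^2$, the function $u(t)=e^{t\mathcal G}p$ converges to $\iint p$ locally uniformly off the diagonal.*

*Proof.* Polynomials have arbitrary differentials at two distinct points. By (H), the operator $\partial_t-\mathcal G$ is therefore hypoelliptic off the diagonal. For any $t_n\to\infty$, a subsequence of $u(t_n+\cdot)$ converges there in $C^\infty_{\rm loc}$ to a function $u_\infty$.

The identity $\frac d{dt}\|u\|_2^2=-\sum_r\|\delta_ru\|_2^2$ gives $\delta_ru_\infty=0$. Thus $\partial_tu_\infty=\delta_{\mathcal E}u_\infty$. Applying Lemma 3.1(b) to integrals against test functions, we get $\delta_fu_\infty=0$ for all $f$. The complement of the diagonal is connected, so $u_\infty$ is constant in space. Its value is $\iint p$, by conservation of the mean and dominated convergence. ∎

## 4 Many-body time evolution

Let $\widehat H=[H_N,\cdot\,]$ and $\widehat V_r=[\sum_jV_r^{(j)},\cdot\,]$. On $\mathfrak O^{\otimes k}$, the same symbols denote sums over the $k$ factors. Itô's formula gives
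$$\mathbb E\,\pi_k(U_t)=e^{t\mathcal M},\qquad \mathcal M=-i\widehat H-\tfrac12\sum_r\widehat V_r^2,$$
and
$$\partial_t\langle F\rangle_t=\langle\mathcal LF\rangle_t,\qquad \mathcal LF=i[\widehat H,F]-\tfrac12\sum_r[\widehat V_r,[\widehat V_r,F]].$$

Polynomials in noncommuting operators are always symmetrically ordered, and $\mathrm{Op}(p)$ denotes such a polynomial in the generators under discussion. For a fixed matrix $h'$, we have $H_N=N\mathcal E(J/N)+N^{-1}\sum_jh'^{(j)}$. Hence, with $b_a=\{\mathcal E,x_a\}$,
$$i[H_N,J_a]=Nb_a(J/N)+N^{-1}\sum_j(i[h',\tau_a])^{(j)}. \tag{4.1}$$
Let $\mathbf J=N/d+\sum_aJ_a\tau_a$, whose matrix entries are $\mathbf J_{pq}=a_q^*a_p$. The canonical commutation relations give
$$\mathbf J^2=(N-1)\mathbf J+N. \tag{4.2}$$

**Lemma 4.1.** *Let $T_1^n,\dots,T_j^n$ be self-adjoint contractions, and let $\omega_n$ be positive functionals with $\omega_n(1)\le1$. Suppose that reordering any fixed monomial changes its expectation by $o(1)$. Then, along a subsequence, $\omega_n(\mathrm{Op}(p))\to\int p\,d\nu$ for all polynomials $p$, where $\nu$ is a compactly supported positive measure.*

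*Proof.* A subsequential limit $\omega$ is a functional on commutative polynomials with $0\le\omega(|p|^2T_a^2)\le\omega(|p|^2)$. Its GNS representation consists of commuting self-adjoint contractions. Apply the spectral theorem. ∎

By convergence of moments, the spectral distribution of any self-adjoint polynomial in the $T_a^n$ also converges weakly.

### 4.1 Sizes of order $N$

Let $L_a$ and $R_a$ be left and right multiplication by $J_a/N$ on $\mathfrak O$. Take their copies on $\mathfrak O^{\otimes k}$ as generators. They commute up to $O(1/N)$, so Lemma 4.1 applies. By (4.2), the limit measures live on $M^{2k}$. We denote its points by $(x^1,\tilde x^1,\dots,x^k,\tilde x^k)$.

Equation (4.1) gives, in operator norm,
$$i[\widehat H,\mathrm{Op}(p)]=\mathrm{Op}(\delta_{\mathcal E}p)+O(1/N),\qquad i[\widehat V_r,\mathrm{Op}(p)]=\mathrm{Op}(\delta_rp). \tag{4.3}$$
Since $X_a=N(L_a-R_a)$, the symbol of $\mathcal C/N^2$ is $|x-\tilde x|^2$. Thus the size measures the distance between two classical points, in units of $1/N$.

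### 4.2 Bounded sizes

Lift $\mathcal P$ equivariantly to polynomials on $\mathbb R^m$. The normalized trace has the invariant limit measure $dx$. By Schur's lemma, $f\mapsto D_N^{-1/2}f(J/N)$ therefore maps $\mathcal P_\ell\subset L^2(M)$ onto $\mathfrak O_\ell$ as $1+o(1)$ times a unitary, for each fixed $\ell$.

We identify these spaces through the unitaries. Then $i\widehat V_r=\delta_r$. By (4.1), each block $P_{\ell'}i\widehat HP_\ell$ converges to the corresponding block of $\delta_{\mathcal E}$.

### 4.3 Intermediate sizes

For an operator $F$ on $\mathfrak O$ and a weight $w(\ell)$, write $F=\mathcal O(w)$ if
$$P_{\ell'}FP_\ell=0\ \text{ for }|\ell-\ell'|>C,\qquad \|FP_\ell\|\le Cw(\ell).$$
Operators that are $\mathcal O(1)$ are uniformly bounded. For weights with $w(\ell\pm1)\le Cw(\ell)$, these bounds multiply and are preserved by adjoints.

In this subsection the generators are $L_a$ and $Y_a=\Lambda^{-1}X_a$, with symbols $x_a$ and $y_a$. The small parameter is
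$$\varepsilon=\Lambda^{-1}+\Lambda/N .$$

**Lemma 4.2.** *Let $p$ be a fixed polynomial.*

*(a) Lemma 4.1 applies to any sequence of states supported where $\varepsilon=o(1)$, and the limit measure lives on $\Sigma$. Consequently,*
$$\limsup_{K\to\infty}\ \sup_N\big\|\mathrm{Op}(p)\,1_{\{K\le\log\Lambda\le\log N-K\}}\big\|\le\sup_\Sigma|p|. \tag{4.4}$$

*(b) Let $G$ be smooth, and let $G^*(\ell)$ be the supremum of $|G'|+|G''|$ between the values of $\log\Lambda$ at the neighboring sizes. Then*
$$i[\widehat H,G(\log\Lambda)]=\mathrm{Op}(q)G'(\log\Lambda)+\mathcal O(\varepsilon G^*). \tag{4.5}$$

*(c) With the lifted fields (3.2),*
$$i[\widehat H,\mathrm{Op}(p)]=\mathrm{Op}(\delta_{\mathcal E}p)+\mathcal O(\varepsilon),\qquad i[\widehat V_r,\mathrm{Op}(p)]=\mathrm{Op}(\delta_rp). \tag{4.6}$$

*Proof.* (a) The operators $L_a,R_a$ raise the size by at most one. Being self-adjoint, they also lower it by at most one. The $X_a$ preserve the size. Hence $[\Lambda^{-1},L_a]=\mathcal O(\Lambda^{-2})$. The Lie algebra relations now show that all commutators of generators are $\mathcal O(\Lambda^{-1})$. Also $L_a-R_a=\mathcal O(\Lambda/N)$.

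Put $\mathbf L=1/d+\sum_aL_a\tau_a$ and $\mathbf Y=\sum_aY_a\tau_a$. Commuting (4.2) with an element of $\mathfrak O$ and using the Leibniz rule gives the second of the relations
$$\mathbf L^2=\mathbf L+\mathcal O(\varepsilon),\qquad \mathbf{LY}+\mathbf{YL}=\mathbf Y+\mathcal O(\varepsilon),\qquad \sum_aY_a^2=1-\Lambda^{-2}.$$
The first follows directly from (4.2), and the third from the definition of $\Lambda$. The limiting relations define $\Sigma$. For (4.4), apply the conclusion to $|p|^2$ and to vectors attaining the norm.

(b) For a polynomial $f$ of degree at most two, the Leibniz rule gives the exact identity
$$[Nf(J/N),\cdot\,]=\tfrac12\sum_c\big(\partial_cf(L)+\partial_cf(R)\big)X_c .$$
In particular, $\widehat H$ changes the size by at most one. By (4.1),
$$i[\widehat H,X_a]=\sum_c\partial_cb_a(L)X_c+\mathcal O(\varepsilon\Lambda). \tag{4.7}$$
It follows that $i[\widehat H,\Lambda^2]=2\,\mathrm{Op}(q)\Lambda^2+\mathcal O(\varepsilon\Lambda^2)$.

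The diagonal blocks of $[\widehat H,G]$ and $[\widehat H,\Lambda^2]$ vanish. Their adjacent blocks differ by the divided difference of $G$ with respect to $\Lambda^2$. This equals $G'/(2\Lambda^2)+O(\Lambda^{-3}G^*)$, which proves (4.5).

(c) For $p=x_a$, use (4.1). For $p=y_a$, combine (4.7) with (4.5) for $G(u)=e^{-u}$; the result is the field (3.2). The general case follows by the Leibniz rule. The second identity is exact, because $\widehat V_r$ commutes with $\Lambda$ and its commutator acts linearly on the generators. ∎

## 5 Uniform spectral gap: Proof of Theorem 2.3

The contraction $e^{t\mathcal M}$ commutes with $\Pi_k$ and is the identity on its range. It suffices to show that $\limsup_N\|e^{\mathcal M}(1-\Pi_k)\|<1$. Suppose this fails.

### Step 1: Almost invariant vectors

Call an element of $\mathcal H_N^{\otimes k}\otimes\overline{\mathcal H}_N^{\otimes k}$ traceless if all $k^2$ contractions vanish. The orthogonal complement of the traceless tensors is a sum of copies of $\pi_{k-1}$. By induction, every nontrivial irreducible component of $\pi_k$ occurs among the traceless tensors of some order between $1$ and $k$.

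After changing $k$ and passing to a subsequence, we obtain $N_n\to\infty$ and traceless unit vectors $\Psi_n$ with $\|e^{\mathcal M}\Psi_n\|\to1$. The vectors $\Psi_n(t)=e^{t\mathcal M}\Psi_n$ are traceless, and their norms tend to one uniformly on $[0,1]$. The energy identity gives
$$\sum_r\int_0^1\|\widehat V_r\Psi_n(t)\|^2dt=1-\|\Psi_n(1)\|^2\to0. \tag{5.1}$$

Set $\omega_n^t(F)=\langle\Psi_n(t),F\Psi_n(t)\rangle$. Suppose that $F_n$, $[\widehat V_r,F_n]$ and $[\widehat H,F_n]$ are uniformly bounded. Since
$$\omega_n^t(\widehat V_r^2F_n)=\langle\widehat V_r\Psi_n(t),F_n\widehat V_r\Psi_n(t)\rangle+\langle\widehat V_r\Psi_n(t),[\widehat V_r,F_n]\Psi_n(t)\rangle,$$
(5.1) implies, uniformly in $t\in[0,1]$,
$$\omega_n^t(F_n)-\omega_n^0(F_n)=\int_0^t\omega_n^u(i[\widehat H,F_n])\,du+o(1),\qquad \int_0^1|\omega_n^u([\widehat V_r,F_n])|\,du\to0. \tag{5.2}$$

We apply (5.2) to three classes of observables. In each case, Arzelà–Ascoli and a diagonal argument give subsequential limits $\omega^t$ that satisfy the hypotheses of Lemma 3.1(b). These limits are therefore invariant under *every* polynomial Hamiltonian.

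In Steps 2 and 3, fix a pair consisting of one factor $\mathcal H_N$ and one factor $\overline{\mathcal H}_N$. Identify it with $\mathfrak O$ and let all observables act on this pair. Tracelessness says that its size is at least one.

### Step 2: No mass at bounded sizes

Use observables with finitely many nonzero blocks, all at sizes $\ell\ge1$, as in Section 4.2. Here $f$ acts by $F\mapsto[\delta_f,F]$. The limit is given by a positive operator $\rho^t$ of trace at most one, which commutes blockwise with every $\delta_f$.

Taking $f\in\mathcal P_1$ shows that $\rho^t=\sum_{\ell\ge1}p_\ell P_\ell$. By (3.1), we have $P_{\ell+1}\delta_{z^2}P_\ell\neq0$. Thus $p_{\ell+1}=p_\ell$ for all $\ell\ge1$, and finiteness of the trace forces $\rho^t=0$. This holds for every subsequential limit, so
$$\omega_n^{1/2}(1_{\{\Lambda\le L\}})\to0\qquad\text{for each fixed }L. \tag{5.3}$$

### Step 3: No mass at intermediate sizes

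We claim that
$$\lim_{\alpha\downarrow0}\ \limsup_n\ \omega_n^{1/2}(1_{\{\Lambda\le\alpha N_n\}})=0. \tag{5.4}$$
Otherwise, by (5.3), there are a subsequence, $L_n\to\infty$ and $\alpha_n\to0$ for which the window $L_n\le\Lambda\le\alpha_nN_n$ has mass bounded away from zero.

Choose cutoffs $\chi_n=\chi_n(\log\Lambda)\in[0,1]$ that equal one on this window, are supported in $\sqrt{L_n}\le\Lambda\le\sqrt{\alpha_n}N_n$, and satisfy $\|\chi_n'\|_\infty+\|\chi_n''\|_\infty\to0$. By (4.5), $\|[\widehat H,\chi_n]\|\to0$.

Apply Step 1 to $F_n=\chi_n\mathrm{Op}(p)\chi_n$, using Lemma 4.2. At $t=1/2$ we obtain a nonzero finite measure on $\Sigma$ that is invariant under all the fields (3.2). Invariance under $SU(d)$ makes it a multiple of the natural volume.

The linearized Hamiltonian flow preserves volume on $TM$, whose fibers have dimension $2d-2$. Polar coordinates then show that (3.2) has divergence $-(2d-2)q_f$ on $\Sigma$. Hence $q_f=0$ for every real $f$, so every polynomial Hamiltonian flow is isometric. This is false for the twist flow of $f=|\varphi_1|^4$, and (5.4) follows.

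### Step 4: Contradiction at sizes of order $N$

Use the observables of Section 4.1. At $t=1/2$, the limit is a probability measure $\nu$ on $M^{2k}$ that is invariant under all diagonal polynomial Hamiltonian flows. Define
$$S_f=\sum_{i=1}^k\big(f(x^i)-f(\tilde x^i)\big).$$
The symbol of $\widehat V_r/N$ is $S_{x_{V_r}}$. By (5.1) and continuity in $t$, this function vanishes on $\mathrm{supp}\,\nu$.

The support is invariant, so the functions $f$ with $S_f=0$ on it form a Lie ideal of $\mathcal P$. By (H), some $V_r$ is not scalar. The ideal therefore contains $\mathcal P_1$. Since $\{\mathcal P_1,\mathcal P_\ell\}$ spans $\mathcal P_\ell$ for $\ell\ge1$, it is all of $\mathcal P$.

It follows that the multisets $\{x^i\}$ and $\{\tilde x^i\}$ agree on $\mathrm{supp}\,\nu$. In particular, $\nu$-almost surely $x^1=\tilde x^j$ for some $j$. But (5.4), applied to the pair $(1,j)$, gives $\nu(x^1=\tilde x^j)=0$ for every $j$. This contradiction proves the theorem. ∎

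## 6 Growth of the operator size

**Proposition 6.1.** *For every $\eta>0$ there is $K$ such that, for all sufficiently small $s>0$, all large $N$, all unit vectors $Z$ and all $t\ge0$,*
$$\langle\Lambda^s\rangle_t\le Ce^{s(\lambda+\eta)t}\langle\Lambda^s\rangle_0. \tag{6.1}$$
*If $\eta<\lambda$, then also*
$$\langle\Lambda^{-s}\rangle_t\le Ce^{-s(\lambda-\eta)t}\langle\Lambda^{-s}\rangle_0+CN^{-s}+C\int_0^te^{-s(\lambda-\eta)(t-u)}\big\langle1_{\{\Lambda\le e^{2K}\}}\big\rangle_u\,du. \tag{6.2}$$
*The constant $C$ depends on $\eta$ and $s$, but not on $Z$.*

*Proof.* Let $\eta_1$ be small in terms of $\eta$, and take $\psi$ from Lemma 3.2 with error $\eta_1$. Choose a smooth function $\chi$ with values in $[0,1]$ that is supported in $[K,\log N-K]$, equals one on $[2K,\log N-2K]$, and satisfies $|\chi'|+|\chi''|\le C/K$. We also write $\chi$ for $\chi(\log\Lambda)$.

For $\varsigma=\pm s$, define
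$$w=\exp\Big(\varsigma\int_0^{\log\Lambda}\chi(u)\,du\Big),\qquad F=w+\varsigma\,\mathrm{Re}\big(\mathrm{Op}(\psi)\chi w\big),$$
where $\mathrm{Re}\,T=(T+T^*)/2$. The weight $w$ is comparable to $\Lambda^\varsigma$, with constants depending on $K$. For small $s$,
$$(1-\eta_1)w\le F\le(1+\eta_1)w.$$

At sizes in or adjacent to the support of $\chi$, we have $\varepsilon\le Ce^{-K}$. The noise generators commute with $\Lambda$. Thus (4.5) and (4.6) give
$$\mathcal Lw=\varsigma\,\mathrm{Op}(q)\chi w+\mathcal O(se^{-K}w),$$
$$\mathcal L\big(\mathrm{Op}(\psi)\chi w\big)=\mathrm{Op}(\mathcal G\psi)\chi w+\mathcal O\big((K^{-1}+s)w\big).$$
The implied constants depend on $\psi$, but not on $K$ or $s$.

Conjugation by $w^{1/2}$ changes $\mathrm{Op}(p)\chi$ by $\mathcal O(e^{-K})$. Apply (4.4) to $p=q+\mathcal G\psi-\lambda$. For $K$ large and $s$ small, we obtain
$$\big\|w^{-1/2}(\mathcal LF)w^{-1/2}-\varsigma\lambda\chi\big\|\le3\eta_1s.$$

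For $\varsigma=s$, this implies $\mathcal LF\le s(\lambda+\eta)F$. For $\varsigma=-s$, it implies
$$\mathcal LF\le-s(\lambda-\eta)F+s\lambda(1-\chi)w\le-s(\lambda-\eta)F+C1_{\{\Lambda\le e^{2K}\}}+CN^{-s}.$$
Grönwall's inequality proves both claims. ∎

**Lemma 6.2.** *Consider any sequences $N\to\infty$, unit vectors $Z=Z^N$ and times $t_N\to\infty$. Suppose there are $s,C>0$ such that, for every $T$,*
$$\limsup_N\big\langle(\Lambda/N)^{-s}\big\rangle_{t_N-T}\le C.$$
*Then $\langle\mathrm{Op}(p)\rangle_{t_N}\to\iint_{M^2}p$ for every polynomial $p$ in the generators $L_a,R_a$.*

*Proof.* By Lemma 4.1, (4.3) and Arzelà–Ascoli, the states at times $t_N+u$ converge along a subsequence to probability measures $\nu^u$ on $M^2$. These satisfy $\partial_u\int p\,d\nu^u=\int\mathcal Gp\,d\nu^u$. The equation extends to smooth $p$ by density, so
$$\int p\,d\nu^0=\int e^{T\mathcal G}p\,d\nu^{-T}.$$
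The hypothesis and lower semicontinuity give $\int|x-\tilde x|^{-s}d\nu^{-T}\le C$ for all $T$. The measures $\nu^{-T}$ thus have uniformly small mass near the diagonal. Let $T\to\infty$ and apply Lemma 3.3. Every subsequential limit equals $\iint p$. ∎

## 7 Proofs of Theorems 2.1 and 2.2 and of Corollary 2.4

### Proof of Theorem 2.1

**Positivity of $\lambda$.** Let $Z=\mathcal B/\|\mathcal B\|_{\rm HS}$, which has size one. The representation $\pi_1\otimes\overline{\pi_1}$ is equivalent to $\pi_2$. The Haar average of $|Z\rangle\langle Z|$ is $(1-P_0)/(D_N^2-1)$. Since $\sum_{\ell\le L}P_\ell$ has Hilbert–Schmidt norm $D_L$, Theorem 2.3 gives
$$\mathbb P(\ell_t\le L)\le C_2D_Le^{-c_2t}+\frac{D_L^2}{D_N^2-1}. \tag{7.1}$$

Fix a large $t$ and take $L$ to be a small multiple of $e^{c_2t/(d-1)}$. For large $N$, the right side is at most $1/2$. Hence $\langle\Lambda^s\rangle_t\ge c\,e^{sc_2t/(d-1)}$. Comparing with (6.1), then letting $t\to\infty$ and $\eta\to0$, yields
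$$\lambda\ge\frac{c_2}{d-1}>0.$$

For the almost sure statement, apply Itô's formula to the function $\psi$ of Lemma 3.2. By (3.3),
$$\big|\log|d\Phi_t(x)y|-\lambda t\big|\le\eta t+C+|m_t|,$$
where $m_t$ is a martingale with quadratic variation $O(t)$. Almost surely $m_t/t\to0$, and $\eta$ is arbitrary.

**Part (i).** We may assume $\eta<\lambda$. Choose $s\le1$ with $s\lambda<c_2$, and insert (7.1) into (6.2). Together with (6.1), this gives
$$\langle\Lambda^s\rangle_t\le C\big(\Lambda_0e^{(\lambda+\eta)t}\big)^s,\qquad \langle\Lambda^{-s}\rangle_t\le C\big(\Lambda_0e^{(\lambda-\eta)t}\big)^{-s}+CN^{-s}, \tag{7.2}$$
with $\Lambda_0=1$. Markov's inequality proves the bound on $\ell_t$. Jensen's inequality gives $\langle\Lambda^2\rangle_t\ge\langle\Lambda^{-s}\rangle_t^{-2/s}$. Since $\mathcal C\ge\Lambda^2/2$ at nonzero sizes, the OTOC bound follows from (2.1).

**Part (ii).** We argue for general $\Lambda_0$ satisfying (7.2), which also prepares the next proof. Set $T_N=\lambda^{-1}\log(N/\Lambda_0)$, and choose $\eta$ small in terms of $\epsilon$.

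For $t\le(1-\epsilon)T_N$, the first bound in (7.2) gives $\langle(\Lambda/N)^s\rangle_t\to0$ uniformly. Since $\Lambda\le CN$, we conclude that
$$\sup_{t\le(1-\epsilon)T_N}\langle\mathcal C/N^2\rangle_t\to0. \tag{7.3}$$

For $t\ge(1+\epsilon/2)T_N$, the second bound gives $\langle(\Lambda/N)^{-s}\rangle_t\le C$. Lemma 6.2 therefore applies to every sequence $t_N\ge(1+\epsilon)T_N$, so
$$\sup_{t\ge(1+\epsilon)T_N}\Big|\langle\mathrm{Op}(p)\rangle_t-\iint p\Big|\to0. \tag{7.4}$$

The operator $N^{-2}[\mathcal A,\cdot\,]^2$ is bounded by $(\mathrm{tr}A^2)\,\mathcal C/N^2$. Its symbol is $(x_A-\tilde x_A)^2$, which has integral $2\sigma_A$. Now (2.1), (7.3) and (7.4) prove (ii). ∎

### Proof of Theorem 2.2

Take $Z=|\varphi^{\otimes N}\rangle\langle\varphi^{\otimes N}|$. For any rank-one projection $Z'=|\xi\rangle\langle\xi|$ on $\mathcal H_N$, with one-particle density matrix $\gamma$, the trace of (4.2) gives
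$$\langle Z',\mathcal CZ'\rangle=2\sum_a\mathrm{Var}_\xi(J_a)=2N^2(1-\mathrm{tr}\gamma^2)+2N(d-1). \tag{7.5}$$
In particular, $\langle\Lambda^s\rangle_0\le CN^{s/2}$.

Let $(F_i)$ be an orthonormal basis of $\bigoplus_{\ell\le L}\mathfrak O_\ell$. By Schur's lemma, $\sum_iF_i^*F_i=D_L^2/D_N$. Hence
$$\sum_{\ell\le L}\|P_\ell Z'\|^2=\sum_i|\langle\xi,F_i\xi\rangle|^2\le\frac{D_L^2}{D_N}\le C\Big(\frac{(1+L)^2}N\Big)^{d-1}.$$
Dyadic summation gives $\langle\Lambda^{-s}\rangle_0\le CN^{-s/2}$ for $s\le1$. Since $Z_t$ remains a rank-one projection, the same inequality bounds the integral in (6.2) by $C/N$.

Thus (7.2) holds with $\Lambda_0=\sqrt N$, uniformly in $\varphi$. Now $T_N=t_*/2$. The first claim follows from (7.3) and (7.5). For the second, use (7.4) with $\iint|x-\tilde x|^2=2(1-1/d)$, together with (7.5) and $\|\gamma-1/d\|_{\rm HS}^2=\mathrm{tr}\gamma^2-1/d$. ∎

### Proof of Corollary 2.4

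(i) Absorb $\rho$ into $G_k$, and write the trace using a cyclic shift on $\mathcal H_N^{\otimes k}$. The correlator is then a matrix element of $\mathbb E\,\pi_k(U_t)$ between two vectors of norm at most $D_N^{k/2}$. By Theorem 2.3, its distance from the Haar value is at most $C_kD_N^ke^{-c_kt}$. This is below $N^{-p}$ for $t\ge C\log N$.

(ii) The purity is the expectation, in two copies of the state, of the operator that swaps $n$ particles between the copies. Its mean therefore differs from the Haar value by at most $C_2D_Ne^{-c_2t}$.

The Haar average of two copies is $(1+S)/(D_N(D_N+1))$, where $S$ is the full swap. The $n$-particle marginal of $1/D_N$ is $1/D_n$. These two facts give the stated value. ∎

## 8 Conclusions and future directions

For interacting bosons on a finite lattice with weak noise, the Lyapunov exponent of the Hartree flow determines the growth of operators, the lifetime of every condensate and the scrambling time. The system remains scrambled at all later times. Several questions are left open.

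- **Weak-noise limit.** Our constants come from compactness. It would be interesting to relate their dependence on the noise strength to the chaotic and regular regions of the noiseless flow.
- **Large lattices.** Estimates uniform in $d$ are needed to study the spatial spreading of the OTOC at large filling.
- **Individual states.** For the OTOC in a single prescribed state, and for higher moments, we obtain saturation by time $C\log N$ but do not identify the optimal constant.
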